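\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cD}{{\cal D}}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\n}{\mathsf n}
\newcommand{\rr}{\mathsf r}
\newcommand{\vv}{\mathsf v}
\newcommand{\e}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\vr}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\title{Long-Time Resolution of Magnetic Multi-Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

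\begin{document}
\maketitle

\begin{abstract}
We consider the planar Abelian Higgs model for an interval of couplings on the Type II side of the critical one. The initial data are close, in the energy norm, to a collection of widely spaced unit vortices. No symmetry, spatial decay or extra smoothness is assumed. We prove that the solution resolves into free vortices in the mean. Along a set of times of density one, the distances between the vortices tend to infinity, and near each vortex the solution approaches a Lorentz-boosted vortex in the local energy norm. In particular, this regime contains no multi-vortex bound states and no breathers. The proof classifies the invariant measures of the flow.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the behaviour as $t\to\infty$ of collections of vortices in the Abelian Higgs model. A configuration is a pair $U=(\psi,A):\R^2\to\mathbb C\times\R^2$. Its Ginzburg-Landau energy is
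\[
 \E(U)=\frac12\int_{\R^2}\Big\{|\nabla_A\psi|^2+B^2+\frac\lam2(1-|\psi|^2)^2\Big\},
\]
where $\nabla_A=\nabla-iA$ and $B=\curl A$. Let $G_U\chi=(i\chi\psi,\nabla\chi)$ be the generator of gauge transformations. With momenta $\Pi=(\pi,E)$ and scalar potential $A_0$, the Higgs model reads
\begin{equation}\label{eq:higgs}
 \p_tU=\Pi+G_UA_0,\qquad \p_t\Pi=-\E'(U)+(iA_0\pi,0),\qquad G_U^*\Pi=0 .
\end{equation}
The last equation is the Gauss law. The system is Lorentz invariant and conserves $\cH=\E(U)+\frac12\|\Pi\|_2^2$. It has a static solution of degree one, the {\it vortex} $Q$. The critical coupling is $\lam=1/2$, and for $\lam>1/2$ (Type II) distant vortices repel.

Gustafson and Sigal \cite{gs} showed that a solution which starts near a collection of widely spaced vortices keeps this form for a long but finite time, and they derived the law of motion of the centres. In their analysis the remainder is only shown to stay small. It is natural to ask what happens in the end. Do the vortices separate? Does each of them shed the remainder and become a free particle?

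Three effects stand in the way. First, Klein-Gordon waves in the plane disperse slowly, while the nonlinearity is quadratic. Second, each vortex has an internal mode, which the linear flow does not damp. Third, vibrating vortices exert a force on each other which can be attractive (see \cite{ammw}). At distance $R$ it decays roughly like $e^{-0.47R}$, while the static repulsion decays like $e^{-R}$. So it is not clear that vortices separate at all.

We answer both questions in the sense of time averages. Let $\lam$ lie in an interval $(1/2,\lam_*)$, and let the data be close in $H^1\times L^2$ to $m\ge1$ widely spaced vortices. Let $R(t)$ be the least distance between the vortices. Let $d_\rho(t)$ measure, in the energy norm on discs of radius $\rho$ about the vortices, the distance of the solution from boosts of $Q$. We prove that
\begin{equation}\label{eq:informal}
 \frac1T\int_0^T\Big(d_\rho(t)^2+\frac1{R(t)}\Big)\,dt\longrightarrow0\qquad(T\to\infty)
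\end{equation}
for every $\rho$, uniformly in the data. The precise statement is Theorem \ref{thm:main}.

The result has three limitations. We do not prove convergence along {\it all} times, nor convergence of the velocities. The number $\lam_*$ is not explicit. Finally, the proof uses two computer-assisted facts about the vortex at $\lam=1/2$, which we take from \cite{l1} and state in Section \ref{sec:spec}.

The closest earlier results for (\ref{eq:higgs}) are the following.

\begin{center}\small
\begin{tabular}{|l|l|l|l|}\hline
 &Vortices&Data&Conclusion\\ \hline
Stuart \cite{st}&several, $\lam\approx\frac12$&well prepared&motion law, finite time\\
Gustafson \cite{g}&one&energy space&orbital stability\\
Gustafson-Sigal \cite{gs}&several, $\lam>\frac12$&well prepared&motion law, finite time\\
L\"uhrmann et al.\ \cite{l1,l2,l3}&one, $\lam=\frac12$&equivariant, weighted&asymptotic stability\\ \hline
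\end{tabular}
\end{center}

The theorem of L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani gives decay at all times, with rates, and in that respect it is stronger than (\ref{eq:informal}). Its symmetry assumption fixes the centre of the vortex and excludes multi-vortex states. To our knowledge there is no earlier result on the relaxation of several gauged vortices. For kinks on the line with an internal mode, see \cite{kmm,km,cly}.

Our method is to pass from time averages to an invariant measure. A stationary random solution has finite energy, so one can use the dilation identity with its unbounded weight, and no dispersive estimate is needed. The reduction of asymptotic stability to a rigidity theorem follows Martel and Merle \cite{mm}, and time spectra of limit trajectories were used by Komech and Komech \cite{kk}. We combine these ideas with virial estimates as in \cite{kmm} and a normal form as in \cite{sh}. The internal mode is controlled by the Fermi golden rule \cite{si,sw}, through a functional modelled on that of \cite{km}. We let the size of this functional depend on the amplitude of the mode. This gains a power of the amplitude, which is enough to show that the static repulsion prevails.

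Section \ref{sec:pre} contains preliminaries and the results. Section \ref{sec:proofs} derives them from three estimates. These estimates and the spectral lemma are proved in Section \ref{sec:key}. Technical points are collected in Section \ref{sec:app}.

\medskip\noindent{\bf Notation.}
For a pair $v=(v_\psi,v_A)$ we put $Jv=(v_\psi,0)$. The gradient $\nabla v$ is covariant on $v_\psi$, with respect to the potential of the reference vortex or multi-vortex. The bracket $\lan\cdot,\cdot\ran$ is the real $L^2$ product, $\|\cdot\|$ is its norm, and $\lan x\ran=(1+|x|^2)^{1/2}$. Constants may depend on $\lam$ and $m$. The symbol $o(1)$ denotes a quantity which tends to zero with $\e$, uniformly in the solution.

\section{Ginzburg-Landau preliminaries and results}\label{sec:pre}

\subsection{The vortex and its linearization}

Throughout, $1/2\le\lam<2$. The vortex is $Q=(\phi,{\bf a})=(f(r)e^{i\theta},a(r)\nabla\theta)$, and we put $M=\E(Q)$ and $w=1-f^2$. Its magnetic field is positive and comparable to $r^{-1/2}e^{-r}$ at infinity, and $w=O(e^{-\sqrt{2\lam}\,r})$; see \cite{jt,gs}.

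Let $G=G_Q$, so that $G^*v=\Im\bar\phi v_\psi-\dv v_A$. The gauge-fixed Hessian $L=\E''(Q)+GG^*$ has the quadratic form, for $v=(\xi,\alpha)$,
\begin{equation}\label{eq:L}
\begin{split}
 \lan v,Lv\ran=\|\nabla v\|^2+\int\big\{&2\lam(\Re\bar\phi\xi)^2+(\Im\bar\phi\xi)^2+f^2|\alpha|^2\\
 &-\lam w|\xi|^2-4\alpha\cdot\Im(\bar\xi\nabla\phi)\big\}.
\end{split}
\end{equation}
Away from the origin we use the four real components of $(e^{-i\theta}\xi,\alpha)$, which we call {\it channels}. In them $L=-\Delta+\mathsf M$ up to terms with exponentially small coefficients, where $\mathsf M=\operatorname{diag}(2\lam,1,1,1)$.

The translation modes $T_i=(\nabla_i\phi,\p_i{\bf a}-\nabla{\bf a}_i)$ satisfy $LT_i=0$ and $G^*T_i=0$. We call $v$ {\it radial} if $v=(v_1(r)e^{i\theta},v_2(r)\nabla\theta)$ with $v_1,v_2$ real. Then $G^*v=0$. Let $N_2(v)$ be the quadratic part of $\E'(Q+v)$.

\begin{lem}[spectral properties]\label{lem:spec}
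There is $\lam_*\in(1/2,1)$ such that the following holds for $1/2<\lam<\lam_*$.
\begin{enumerate}
\item[(a)] $L$ has a normalized radial eigenfunction $Y$ with eigenvalue $\omega^2\in(0.5,0.779)$.
\item[(b)] Let $\tau\in\R$, $v\in H^1_{loc}$, $\nabla v\in L^2$ and $Lv=\tau^2v$. If $G^*v=0$ and $v\perp T_1,T_2,Y$, then $v=0$. If $\tau^2>2\lam$, then $v=0$ without these side conditions.
\item[(c)] There is a radial solution of $Le=4\omega^2e$ with $|e|+|\nabla e|\lesssim\lan x\ran^{-1/2}$ and $\Gamma:=\lan N_2(Y),e\ran\ne0$.
\end{enumerate}
\end{lem}

This is proved in Section \ref{sec:spec}. By (a), $Y$ decays at the exponential rate $\sqrt{1-\omega^2}>0.47$. We set $F=N_2(Y)-\lan N_2(Y),Y\ran Y$. Since $Y\perp e$, we have $\lan F,e\ran=\Gamma$.

\subsection{Multi-vortex states}

For $z=(z_1,\dots,z_m)$ put $R=R(z)=\min_{j\ne l}|z_j-z_l|$, with $R=\infty$ if $m=1$, and
\[
 Q_z=(\psi_z,A_z)=\Big(\prod_j\phi(\cdot-z_j),\ \sum_j{\bf a}(\cdot-z_j)\Big).
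\]
Let $G_z$ and $L_z$ be the analogues of $G$ and $L$ at $Q_z$. Formula (\ref{eq:L}) holds for $L_z$ with $\psi_z$ in place of $\phi$. A pair $v$ is transplanted to the $j$-th vortex by
\[
 \iota_jv=\Big(v_\psi(\cdot-z_j)\prod_{l\ne j}\phi(\cdot-z_l),\ v_A(\cdot-z_j)\Big).
\]
We write $T_{ji}=\iota_jT_i$, $T_j=(T_{j1},T_{j2})$ in multi-vortex formulas, and $Y_j=\iota_jY$. For $\lam>1/2$ and large $R$, it is shown in \cite[Sections 4.1, 4.2, 4.4]{gs} that
\begin{equation}\label{eq:gs}
 \E(Q_z)-mM\asymp R^{-1/2}e^{-R},\qquad\|\E'(Q_z)\|\lesssim R^{-1/4}e^{-R},
\end{equation}
and that $\lan u,L_zu\ran\gtrsim\|u\|_{H^1}^2$ whenever
\begin{equation}\label{eq:orth}
 G_z^*u=0,\qquad\lan u,T_{ji}\ran=0\quad\text{for all }j,i.
\end{equation}
By the implicit function theorem, as in \cite{gs}, a configuration near some $Q_{z'}$ can be written after a gauge transformation as $U=Q_z+u$, with $u$ small and (\ref{eq:orth}). This representation is locally unique. Expanding the energy, we find $R_0$ and $\e_1$ such that
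\begin{equation}\label{eq:barrier}
 \cH-mM\asymp\|u\|_{H^1}^2+\|\Pi\|^2+R^{-1/2}e^{-R}\qquad\text{if }R\ge R_0,\ \|u\|_{H^1}\le\e_1 .
\end{equation}
Let $\cK_m(\e)$ be the set of such states which satisfy the Gauss law and $\cH\le mM+\e^2$. For small $\e$, (\ref{eq:barrier}) prevents a solution from reaching $R=R_0$ or $\|u\|_{H^1}=\e_1$. So solutions with data in $\cK_m(\e)$ are global, remain in $\cK_m(\e)$, and have $C^1$ centres $z_j(t)$. The Cauchy theory is recalled in Section \ref{sec:cauchy}.

\subsection{Main results}

The squared distance between two states on a disc is defined as
\[
 \inf_\chi\int\big\{|e^{i\chi}\psi-\psi'|^2+|e^{i\chi}\nabla_A\psi-\nabla_{A'}\psi'|^2+|e^{i\chi}\pi-\pi'|^2+|B-B'|^2+|E-E'|^2\big\},
\]
the integral being over the disc. A {\it free vortex} is a translated Lorentz boost of $Q$ with speed at most $1/2$. Consider the distance, on the disc $|x-z_j(t)|<\rho$, from the solution at time $t$ to the set of free vortices centred within distance $1$ of $z_j(t)$. Let $d_\rho(t)$ be its maximum over $j$.

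\begin{thm}\label{thm:main}
Let $1/2<\lam<\lam_*$ and $m\ge1$. There are $\e_0,C>0$ with the following property. Suppose that the data satisfy the Gauss law and, in some gauge and for some $z^0$,
\[
 \|U(0)-Q_{z^0}\|_{H^1}+\|\Pi(0)\|+e^{-R(z^0)/2}\le\e\le\e_0 .
\]
Then the solution of (\ref{eq:higgs}) lies in $\cK_m(C\e)$ for all $t\in\R$, and for every $\rho>0$
\[
 \lim_{T\to\infty}\ \frac1T\int_{t_0}^{t_0+T}\Big(d_\rho(t)^2+\frac1{R(z(t))}\Big)\,dt=0 .
\]
The limit is uniform in $t_0\in\R$ and in the data.
\end{thm}

\begin{cor}\label{cor}
For each such solution there is a set of times of density one along which $R(z(t))\to\infty$ and $d_\rho(t)\to0$ for all $\rho$. If the trajectory is precompact in the energy space, modulo translations and gauge transformations, then $m=1$ and the solution is a free vortex.
\end{cor}

\begin{rem}\rm
The data of \cite[Theorem 2]{gs} which obey the Gauss law satisfy our hypothesis. Unlike there, no relation is required between the separation, the velocities and the size of the remainder.
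\end{rem}

\begin{rem}\rm
The bound $\lam<\lam_*$ enters only through Lemma \ref{lem:spec}. Part (b) of that lemma is false at $\lam=1/2$, where $L$ has non-equivariant threshold resonances. We show that they disappear on the Type II side.
\end{rem}

\section{Proofs}\label{sec:proofs}

\subsection{Reduction to stationary solutions}

Consider the states of $\cK_m(\e)$ with $z_1=0$, in the gauge (\ref{eq:orth}). We say that a sequence of them converges if each $z_l$ converges in $\R^2\cup\{\infty\}$ and if, up to constant phases, $(U,\Pi)$ converges weakly in $H^1_{loc}\times L^2_{loc}$. Vortices which go to infinity are discarded. By (\ref{eq:barrier}) the closure $\cK$ is compact and metrizable, and each of its points lies in $\cK_k(C\e)$ for some $1\le k\le m$.

Let $S_t$ denote the time evolution followed by recentring at $z_1(t)$. By Section \ref{sec:cauchy} it is a continuous flow on $\cK$. Let ${\cal Q}\subset\cK$ be the closed set of free vortices.

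\begin{thm}[rigidity]\label{thm:rigid}
For small $\e$, every $S_t$-invariant probability measure on $\cK$ is supported in ${\cal Q}$.
\end{thm}

\noindent{\bf Proof of Theorem \ref{thm:main}}, assuming Theorem \ref{thm:rigid}.
Invariance of $\cK_m(C\e)$ was shown above. Every limit of the empirical measures $T_n^{-1}\int_0^{T_n}\delta_{S_tx_n}dt$, with $x_n\in\cK$ and $T_n\to\infty$, is invariant. Hence, for each neighbourhood ${\cal O}$ of ${\cal Q}$, the fraction of time spent outside ${\cal O}$ tends to zero uniformly.

The function $\max_{l\ne1}|z_l-z_1|^{-1}$ is continuous on $\cK$ and vanishes on ${\cal Q}$. After relabelling the vortices, this gives the claim about $1/R$. To treat $d_\rho$ we use the following lemma, proved in Section \ref{sec:strong}.

\begin{lem}\label{lem:strong}
There is $C_\rho$ such that, for every $T_0$, all solutions starting in some neighbourhood ${\cal O}$ of ${\cal Q}$ satisfy $\int_0^{T_0}d_\rho^2\,dt\le C_\rho$. Here only the disc about $z_1$ is counted in $d_\rho$.
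\end{lem}

Since $d_\rho$ is bounded, averaging over the starting time shows that the upper limit of the mean of $d_\rho^2$ is at most $mC_\rho/T_0$. Now let $T_0\to\infty$. $\Box$

\medskip\noindent{\bf Proof of Corollary \ref{cor}.}
The first claim follows from Theorem \ref{thm:main} by a diagonal argument. A precompact trajectory therefore has $m=1$ and converges strongly, along a sequence of times, to a free vortex. Its energy $\cH$ and momentum $P$ then satisfy $\cH^2-|P|^2=M^2$. By Lemma \ref{lem:boost} below and (\ref{eq:barrier}), it equals $Q$ in its rest frame. $\Box$

\subsection{Passage to the rest frame}

It suffices to prove Theorem \ref{thm:rigid} for an ergodic measure $\mu$. Then the number $k$ of vortices, $\cH$ and $P$ are almost surely constant. Put $\vv=P/\cH=O(\e)$.

\begin{lem}\label{lem:boost}
Boost a solution in $\cK_k(\e)$ by its velocity $\vv=P/\cH$. The result lies in $\cK_k(C\e)$, has momentum $0$ and has energy $(\cH^2-|P|^2)^{1/2}$. Its world lines stay within a bounded distance of the images of the original ones.
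\end{lem}

The proof is in Section \ref{sec:cauchy}. Let $\Phi(x)$ be the state of the boosted solution at time zero, centred at its first vortex. Then
\[
 \Phi(S_tx)=S_{t'}\Phi(x),\qquad t'=\frac{t-\vv\cdot z_1(t)}{\sqrt{1-|\vv|^2}} .
\]
We have $dt'/dt=h(S_tx)$ for a Borel function $h$ with values in $[1/2,2]$. By Birkhoff's theorem, the normalization of $\Phi_*(h\mu)$ is the limit of the time averages along a trajectory of $S$, so it is invariant. It is carried by states with $P=0$. Theorem \ref{thm:rigid} is thus reduced to the following statement.

\begin{prop}\label{prop:rest}
Let $\e$ be small. If an invariant probability measure is carried by states of $\cK_k(\e)$ with $P=0$, then $k=1$ and $u=\Pi=0$ almost surely.
\end{prop}

We fix such a measure and denote its expectation by $\Ex$. If a bounded function of the state has a bounded time derivative, that derivative has expectation zero. This will be used repeatedly.

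\subsection{Splitting}

Put $b_j=\dot z_j$, ${\bf a}_0=-\sum_jb_j\cdot{\bf a}(\cdot-z_j)$ and $\cD v=(\p_tv_\psi-i{\bf a}_0v_\psi,\p_tv_A)$. With $\sigma=A_0-{\bf a}_0$, equations (\ref{eq:higgs}) become
\begin{equation}\label{eq:mod}
 \cD u=\Pi+\sum_jb_j\cdot T_j+G_U\sigma,\qquad\cD\Pi=-\E'(U)+(i\sigma\pi,0).
\end{equation}
Define $\zeta_j=\lan u,Y_j\ran$, $\varpi_j=\lan\Pi,Y_j\ran$ and $p_{ji}=-\lan\Pi,T_{ji}\ran/\gamma$, where $\gamma=\|T_i\|^2$ is the squared norm of a single-vortex translation mode. Write
\[
 u=\sum_j\zeta_jY_j+\eta,\qquad\Pi=\sum_j(\varpi_jY_j-p_j\cdot T_j)+\Xi,\qquad Z_j=\zeta_j+\frac{i\varpi_j}\omega .
\]
The pair $(\eta,\Xi)$ is the radiation.

Let $\chi_{out}$ be a smooth radial function which vanishes on the unit disc and equals $1$ for $|x|\ge2$. We pass to channels by
\[
 v^\flat=\prod_j\chi_{out}(\cdot-z_j)\,\big(\bar\psi_zv_\psi/|\psi_z|,\ v_A\big),
\]
which takes values in $\R^4$. Let $K=(-\Delta)^{1/2}(1-\Delta)^{-1/2}$ and $\vr=\sum_j\lan x-z_j\ran^{-1.01}$. Our goal is to show that the quantity
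\[
 \n=\ell+\|\nabla\eta\|+\|\vr\Xi\|+\|K\Xi^\flat\|+|p|+R^{1/4}e^{-R/2}+|Z|^{15/8},\qquad\ell=\|\vr\eta\|,
\]
vanishes. Terms involving $R$ are absent if $k=1$. Note that $\n$ does not control $\|\eta\|$ or $\|\Xi\|$, which are only known to be $O(\e)$.

Localized errors will be measured by
\[
 \rr=(|Z|+\n+e^{-0.47R})\,\n+e^{-0.47R}|Z| .
\]
Since $|Z|\le\n^{8/15}$, $e^{-0.47R}\le\n^{0.94}$ and $0.94+16/15>2$, we have
\begin{equation}\label{eq:small}
 \rr+|Z|^2=o(\n),\qquad(|Z|+\n)\,\rr=o(\n^2).
\end{equation}
The Gagliardo-Nirenberg inequality gives
\begin{equation}\label{eq:gn}
 \|\eta\|_4^2\lesssim\e\n,\qquad\|\vr\eta\|_4\lesssim\n,\qquad\big\||\eta||\Xi|\big\|_{L^2+L^{4/3}}\lesssim\e\n .
\end{equation}
For the last bound, split $\Xi$ into the part near the centres, the high frequencies of $\Xi^\flat$, and its low frequencies. The first two are $O(\n)$ in $L^2$, and the third is $O(\sqrt{\e\n})$ in $L^4$.

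\subsection{Effective equations}

By the product rule,
\begin{equation}\label{eq:comm}
 L_z\iota_j-\iota_jL\ \text{ is of first order, with coefficients }\ O\Big(\sum_{l\ne j}e^{-0.99|x-z_l|}\Big).
\end{equation}
Let $v,v'$ be fixed smooth pairs which decay at least like $|x|^CY$. Then the quantities
\[
 \lan\iota_jv,\iota_lv'\ran-\delta_{jl}\lan v,v'\ran,\qquad(L_z\iota_j-\iota_jL)v,\qquad G_z^*\iota_jv-(G^*v)(\cdot-z_j)
\]
are $O(e^{-0.47R})$, and $\cD\iota_jv=-b_j\cdot\iota_j\nabla v+O(|b|e^{-0.47R})$. For functions, these bounds hold in $L^2$ with the weight $\vr^{-1}$. We call them the {\it interaction bounds}.

Set $N(v)=\E'(Q_z+v)-\E'(Q_z)-\E''(Q_z)v$.

\begin{lem}\label{lem:eff}
The quantities $b_j-p_j$, $\dot p_j$, $\dot\zeta_j-\varpi_j$, $\dot\varpi_j+\omega^2\zeta_j+\lan N_2(Y),Y\ran\zeta_j^2$, $\lan\eta,T_{ji}\ran$, $\lan\eta,Y_j\ran$ and $\|\vr^{-1}G_z^*\eta\|$ are $O(\rr)$. Moreover,
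\begin{equation}\label{eq:eta}
\begin{split}
 \cD\eta&=\Xi+G_U\sigma+g_1,\\
 \cD\Xi&=-L_z\eta-\sum_j\zeta_j^2\iota_jF-N(\eta)+(i\sigma\pi,0)+g_2,
\end{split}
\end{equation}
where
\begin{gather*}
 \|\vr^{-1}g_1\|+\|\vr^{-1}g_2\|_{H^{-1}}+\|\vr^2\sigma\|_{H^1}+\|\vr^2N(\eta)\|_{H^{-1}}\lesssim\rr,\\
 \|\sigma\|_{H^1}+\|N(\eta)\|_{H^{-1}}=o(\n).
\end{gather*}
\end{lem}

\noindent{\bf Proof.}
The statements about $\lan\eta,T_{ji}\ran$, $\lan\eta,Y_j\ran$ and $G_z^*\eta$ follow from the interaction bounds. The nonlinearity $N(\eta)$ consists of terms of the types $\eta^2$, $\eta\nabla\eta$ and $\eta^3$, with bounded coefficients. So its bounds follow from (\ref{eq:gn}) and $L^{4/3}\subset H^{-1}$.

Apply $G_z^*$ to the first equation in (\ref{eq:mod}), and use the Gauss law and $G_z^*u=0$. This gives
\[
 \big(-\Delta+|\psi_z|^2+\Re\bar\psi_zu_\psi\big)\sigma=\Im\bar u_\psi\pi+\sum_{j,i}b_{ji}\big(\Im\overline{(T_{ji})_\psi}\,u_\psi-G_z^*T_{ji}\big).
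\]
The operator on the left is uniformly coercive on $H^1$, and its inverse is also bounded with polynomial weights. In $\Im\bar u_\psi\pi$ the terms $\zeta_j\varpi_l$ vanish, because every $(Y_j)_\psi$ is a real multiple of $\psi_z$. Hence (\ref{eq:gn}) gives the bounds on $\sigma$, up to an error $|b|(|Z|+\n+e^{-0.47R})$.

Differentiating $\lan u,T_{ji}\ran=0$ shows that $b-p$ is bounded by $\rr$ plus the same error. So $|b|\lesssim\n$, and that error is $O(\rr)$.

Next differentiate the definitions of $\zeta_j$, $\varpi_j$ and $p_j$. Use $\E'(U)=\E'(Q_z)+L_zu+N(u)$ and the interaction bounds. With the weight $\vr^{-1}$, the term $\E'(Q_z)$ is $O(R^Ce^{-R})=O(\rr)$, and
\[
 N(u)=N(\eta)+\sum_j\zeta_j^2\iota_jN_2(Y)+O(\rr).
\]
No term $\zeta_j^2$ occurs in $\dot p_j$. Indeed, radial pairs are even and the $T_i$ are odd under $v(x)\mapsto-v(-x)$. This proves the scalar equations. Inserting them in (\ref{eq:mod}) gives (\ref{eq:eta}). $\Box$

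\subsection{Conclusion}

The next three propositions are proved in Section \ref{sec:key}.

\begin{prop}[virial estimate]\label{prop:vir}
$\Ex\n^2\lesssim\Ex\ell^2+\Ex|Z|^{15/4}$.
\end{prop}

\begin{prop}[local estimate]\label{prop:loc}
$\Ex\ell^2=o(\Ex\n^2)$.
\end{prop}

\begin{prop}[damping]\label{prop:fgr}
$\Ex|Z|^{15/4}=o(\Ex\n^2)$.
\end{prop}

For small $\e$ they imply $\n=0$ almost surely. This is impossible if $k\ge2$, since then $R<\infty$. If $k=1$ it means that $u=\Pi=0$. Proposition \ref{prop:rest} follows, and with it Theorem \ref{thm:rigid}. $\Box$

\section{Key properties}\label{sec:key}

We write $\mathsf F\doteq\mathsf F'$ if $\Ex(\mathsf F-\mathsf F')=o(\Ex\n^2)$.

\subsection{Virial estimate}

{\bf Proof of Proposition \ref{prop:vir}.}

{\it Step 1: the dilation identity.}
The spatial trace of the stress tensor has integral $\|\pi\|^2+\cV(U)$, where
\[
 \cV(U)=\int\Big\{B^2-\frac\lam2(1-|\psi|^2)^2\Big\}.
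\]
Test the conservation of momentum against $(x-z_1)\chi((x-z_1)/\rho)$, with $\chi$ a cutoff. Take expectations and let $\rho\to\infty$. The energy is finite, so dominated convergence gives
\begin{equation}\label{eq:dil}
 \Ex\big[\|\pi\|^2+\cV(U)\big]=\Ex[b_1\cdot P]=0 .
\end{equation}
The magnetic fields of the vortices are positive, so $\int B(\cdot-z_j)B(\cdot-z_l)\gtrsim|z_j-z_l|^{1/2}e^{-|z_j-z_l|}$. The cross terms of the potential decay faster, since $2\lam>1$. As $\cV(Q)=0$, we obtain
\begin{equation}\label{eq:rep}
 \cV(Q_z)\gtrsim R^{1/2}e^{-R}.
\end{equation}

{\it Step 2: removing the dilations of the individual vortices.}
For a single vortex put $\Lambda_0=\sum_ix_iT_i$ and $\Lambda v=x\cdot\nabla v+(0,v_A)$. Then $\Lambda+\Lambda^*=-2J$. The functional $\cV$ is the derivative of $\E$ under dilations. By gauge invariance, therefore,
\begin{equation}\label{eq:noether}
 \cV(Q+v)=\lan\E'(Q+v),\Lambda_0+\Lambda v\ran
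\end{equation}
for rapidly decaying $v$. Set $X=\sum_j\iota_j(\Lambda_0+\zeta_j\Lambda Y)$. We expand $\cV(U)-\lan\E'(U),X\ran$ as a polynomial in $(\zeta,\eta)$.

\begin{itemize}
\item The constant term is $\cV(Q_z)+o(\n^2)$, by (\ref{eq:gs}).
\item The linear terms vanish for a single vortex, by (\ref{eq:noether}). For several vortices their coefficients are products of static tails. So they are $O(R^Ce^{-R}(|Z|+\n))=o(\n^2)$.
\item The higher terms in $\zeta$ alone also vanish for a single vortex. What remains is $O(e^{-0.47R}|Z|^2)=o(\n^2)$.
\item By (\ref{eq:noether}) and $\E''(Q)Y=\omega^2Y$, the terms bilinear in $\zeta$ and $\eta$ equal $\omega^2\sum_j\zeta_j\lan\eta,\iota_j\Lambda^*Y\ran+o(\n^2)$. All other mixed terms are localized and $o(\n^2)$.
\item The terms quadratic in $\eta$ equal $\|\curl\eta_A\|^2-2\lam\|\Re\bar\psi_z\eta_\psi\|^2+O(\ell\n)$.
\item By (\ref{eq:gn}), the higher terms in $\eta$ equal ${\cal C}+o(\n^2)$. Here and below, ${\cal C}$ stands for the integral of a cubic form in $\eta^\flat$ with constant coefficients.
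\end{itemize}

Differentiating $\lan\Pi,X\ran$ shows that $\lan\E'(U),X\ran\doteq\lan\Pi,\cD X\ran$. By Lemma \ref{lem:eff},
\[
 \cD X=\sum_j\iota_j(\varpi_j\Lambda Y-p_j\cdot\nabla\Lambda_0)+O(\rr).
\]
A direct computation gives $\nabla_i\Lambda_0=T_i+\Lambda T_i$ modulo the range of $G$. Hence
\[
 \lan T_i,\nabla_i\Lambda_0\ran=\gamma-\|JT_i\|^2,\qquad\text{while}\qquad\lan Y,\Lambda Y\ran=-\|JY\|^2 .
\]
The terms $p_j\varpi_j$ vanish by parity, and the terms $p_{j1}p_{j2}$ by reflection symmetry. Using (\ref{eq:small}), we get
\[
 \|\pi\|^2+\lan\Pi,\cD X\ran\doteq\|J\Xi\|^2+\gamma|p|^2-\sum_j\varpi_j\lan\Xi,\iota_j\Lambda^*Y\ran+\sum_{j,i}p_{ji}\lan\Xi,\iota_jv_i\ran
\]
with fixed decaying pairs $v_i$.

Up to $o(\n^2)$, the last sum is the time derivative of $\sum p_{ji}\lan\eta,\iota_jv_i\ran$. Likewise, the sum before it and the bilinear term found above add up to the time derivative of $-\sum_j\varpi_j\lan\eta,\iota_j\Lambda^*Y\ran$. So (\ref{eq:dil}) becomes
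\begin{equation}\label{eq:step2}
 \|J\Xi\|^2+\|\curl\eta_A\|^2-2\lam\|\Re\bar\psi_z\eta_\psi\|^2+\gamma|p|^2+\cV(Q_z)+{\cal C}\doteq O(\ell\n).
\end{equation}

{\it Step 3: equipartition.}
Differentiate $\lan\Xi,J\eta\ran$ using (\ref{eq:eta}). The localized errors are $o(\n^2)$. By the Gauss law,
\[
 \lan J\Xi,G_U\sigma\ran=-\lan\Xi_A,\nabla\sigma\ran-\lan\Pi-\Xi,G_U\sigma\ran=O\big(\n\|\sigma\|_{H^1}+(|Z|+\n)\rr\big)=o(\n^2).
\]
By (\ref{eq:gn}), we also have $\lan i\sigma\pi,\eta_\psi\ran=o(\n^2)$ and $\lan N(\eta),J\eta\ran={\cal C}+o(\n^2)$. Thus (\ref{eq:L}) gives
\[
 \|J\Xi\|^2\doteq\|\nabla\eta_\psi\|^2+2\lam\|\Re\bar\psi_z\eta_\psi\|^2+\|\Im\bar\psi_z\eta_\psi\|^2+{\cal C}+O(\ell^2).
\]
We insert this in (\ref{eq:step2}) and use $\Im\bar\psi_z\eta_\psi=\dv\eta_A+O(\rr)$. The result is
\begin{equation}\label{eq:step3}
 \|\nabla\eta\|^2+\gamma|p|^2+\cV(Q_z)+{\cal C}\doteq O(\ell\n).
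\end{equation}

{\it Step 4: the cubic terms.}
By Lemma \ref{lem:eff},
\begin{equation}\label{eq:flat}
 \p_t\eta^\flat=\Xi^\flat+h_1,\quad\p_t\Xi^\flat=(\Delta-\mathsf M)\eta^\flat+h_2,\qquad\|h_1\|=o(\n),\quad\|h_2\|_{H^{-1}}\lesssim\n .
\end{equation}
Let $m_a^2$ be the diagonal entries of $\mathsf M$. Let $S_a^\pm$ be the part of $m_a\eta_a^\flat\pm i\Xi_a^\flat$ with spatial frequencies at most $1$. Then
\[
 \p_tS_a^\pm=\mp im_aS_a^\pm+O_{L^2}(\n),\qquad\|S_a^\pm\|_4^2\lesssim\e\n .
\]
The high frequencies of $\eta^\flat$ are $O(\n)$ in $L^2$. So, up to $O(\e\n^2)$, ${\cal C}$ is a linear combination of the integrals $I=\int S_a^\pm S_b^\pm S_c^\pm$. Each of them satisfies
\[
 \dot I=-i(\pm m_a\pm m_b\pm m_c)I+O(\e\n^2).
\]
The bracket is never zero, because $1\le m_a<2$. Hence ${\cal C}\doteq0$.

{\it Step 5: the momenta.}
Differentiate $\lan\Xi,\vr^2\eta\ran$ using (\ref{eq:eta}), and $\lan\Xi^\flat,K^2\eta^\flat\ran$ using (\ref{eq:flat}). Since $\|K\eta^\flat\|_{H^1}\lesssim\|\nabla\eta\|+\ell$, this gives
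\[
 \Ex\big[\|\vr\Xi\|^2+\|K\Xi^\flat\|^2\big]\lesssim\Ex\big[(\|\nabla\eta\|+\ell)\n\big]+o(\Ex\n^2).
\]
Together with (\ref{eq:rep}), (\ref{eq:step3}) and Young's inequality, this proves the proposition. $\Box$

\subsection{Local estimate}

{\bf Proof of Proposition \ref{prop:loc}.}
Let $\vr_0=\lan x\ran^{-1.01}$, and fix $\vartheta>0$. The logarithmic Hardy inequality, applied to $|v|$, gives
\begin{equation}\label{eq:hardy}
 \|\vr_0v\|\le C_\vartheta\|\vr_0^2v\|+\vartheta\|\nabla v\| .
\end{equation}
It also shows that a sequence with bounded $\|\vr_0v\|+\|\nabla v\|$ is precompact in the norm $\|\vr_0v\|$.

We claim that, for each $\tau_0$, there is $C$ such that for $|\tau|\le\tau_0$
\begin{equation}\label{eq:ell}
 \|\vr_0v\|\le\vartheta\|\nabla v\|+C\Big(\|\vr_0^2(L-\tau^2)v\|_{H^{-1}}+\|\vr_0^2G^*v\|+\sum_i|\lan v,T_i\ran|+|\lan v,Y\ran|\Big).
\end{equation}
Otherwise there is a sequence with $\|\vr_0v_n\|=1$ and $\|\nabla v_n\|\le1/\vartheta$, along which the bracket tends to zero. Its limit contradicts Lemma \ref{lem:spec}(b). The inequality extends to the complexification.

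Fix $j$, and put $v=\iota_j^*\eta$ and $v'=\iota_j^*\Xi$. These are functions of the state, with values in fixed Hilbert spaces. By Lemma \ref{lem:eff}, (\ref{eq:comm}) and (\ref{eq:small}),
\[
 \p_tv=v'+\gamma_1,\qquad\p_tv'=-Lv+\gamma_2,\qquad\|\vr_0^2\gamma_1\|+\|\vr_0^2\gamma_2\|_{H^{-1}}=o(\n).
\]
The other vortices contribute $o(\n)$ here because $\vr_0$ is small near them. The last three terms in (\ref{eq:ell}) are $o(\n)$ as well, and $\|\nabla v\|+\|\vr_0v'\|\lesssim\n$.

The flow acts on $L^2$ of the invariant measure as a strongly continuous unitary group. By the spectral theorem, there is a unitary map $v\mapsto\hat v$ onto an $L^2$ space on which $\p_t$ is multiplication by a function $i\tau$. This map extends to functions with values in a Hilbert space, and it commutes with operators acting in $x$. Almost everywhere,
\[
 i\tau\hat v=\hat v'+\hat\gamma_1,\qquad(L-\tau^2)\hat v=\hat\gamma_2+i\tau\hat\gamma_1 .
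\]
Choose $\tau_0=C_\vartheta/\vartheta$. Where $|\tau|>\tau_0$, use the first equation and (\ref{eq:hardy}). Where $|\tau|\le\tau_0$, use the second equation and (\ref{eq:ell}). After squaring and integrating,
\[
 \Ex\|\vr_0v\|^2\lesssim\big(\vartheta^2+C'_\vartheta\,o(1)\big)\Ex\n^2 .
\]
Finally, $\ell\lesssim\sum_j\|\vr_0\iota_j^*\eta\|$ for large $R$, and $\vartheta$ is arbitrary. $\Box$

\subsection{Damping of the internal modes}

We shall test the equation on discs which may contain several vortices. For this we need exact scattering states of $L_z$. They are constructed in Section \ref{sec:scat}.

\begin{lem}\label{lem:scat}
For large $R$ there are solutions $e_j$ of $L_ze_j=4\omega^2e_j$, depending differentiably on $z$, with the following property. On the unit disc about any point $x$, the $H^1$ norms of $e_j$, $\cD e_j/|b|$ and $R^{1/2}(e_j-\iota_je)$ are $O(\sum_l\lan x-z_l\ran^{-1/2})$.
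\end{lem}

\noindent{\bf Proof of Proposition \ref{prop:fgr}.}
For $0<\delta<\e$ put
\[
 \beta=e^{-8R/15}+\delta,\qquad\Omega=(|Z|^2+\beta)^{-1/8},\qquad r_*=\Omega^{1.03}.
\]
Then $\Omega^{-1}=o(1)$. By Lemma \ref{lem:eff}, $\dot Z_j=-i\omega Z_j+O(\n)$. Hence
\begin{equation}\label{eq:Om}
 |Z|\le\Omega^{-4},\qquad\Omega\le e^{R/15},\qquad\Omega^{1/2}|Z|^2\le\n,\qquad|\dot\Omega|\lesssim\Omega^5\n .
\end{equation}
Let $\chi_j$ be a smooth cutoff to the disc of radius $r_*$ about $z_j$, scaled from a fixed one. Define
\[
 C_j=\lan\Xi,\chi_je_j\ran-2i\omega\lan\eta,\chi_je_j\ran .
\]
On the support of $\chi_j$, the $H^1$ norm of $e_j$ is $O(r_*^{1/2})$ and $\vr^{-1}\lesssim r_*^{1.01}$. Therefore $|C_j|\lesssim\Omega^{1.56}\n$.

We differentiate $C_j$ using (\ref{eq:eta}). The contributions are as follows.
\begin{itemize}
\item The quadratic source gives $-\sum_l\zeta_l^2\lan\iota_lF,\chi_je_j\ran=-\Gamma\zeta_j^2+o(|Z|^2)$.
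\item The commutator of $L_z$ with $\chi_j$ gives
\[
 |\lan2\nabla\chi_j\cdot\nabla\eta+\eta\Delta\chi_j,e_j\ran|\lesssim r_*^{-0.49}\n\le\Omega^{-0.504}\n .
\]
\item The terms $g_1$, $g_2$, $N(\eta)$ and those containing $\sigma$ give $O(r_*^{2.52}\rr)=O(\Omega^{2.6}\rr)$.
\item The time derivative of $\chi_je_j$ gives $O(\Omega^4\n\cdot\Omega^{1.56}\n)$.
\end{itemize}
Thus
\[
 \dot C_j+2i\omega C_j=-\Gamma\zeta_j^2+o(|Z|^2)+O\big(\Omega^{-0.504}\n+\Omega^{2.6}\rr+\Omega^{5.56}\n^2\big).
\]

After multiplication by $\Omega|Z|^2$, every error here is $o(\n^2)$. This follows from (\ref{eq:Om}). For instance, the last term of $\rr$ contributes at most
\[
 \n\,\Omega^{3.1}|Z|e^{-0.47R}\le\n\,|Z|^{0.225}e^{-0.47R}\le\n^{2.06}.
\]
Now differentiate $\Omega\bar Z_j^2C_j$. The errors coming from $\dot\Omega$ and $\dot Z_j+i\omega Z_j$ are $O(\Omega^{-1.44}\n^2)$. Since $\Gamma\ne0$, we conclude that $\Omega\bar Z_j^2\zeta_j^2\doteq0$.

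We have $4\bar Z_j^2\zeta_j^2=|Z_j|^4+2|Z_j|^2\bar Z_j^2+\bar Z_j^4$. Differentiating $\Omega|Z_j|^2\bar Z_j^2$ and $\Omega\bar Z_j^4$ shows that both are $\doteq0$, the errors being $O(\Omega|Z|^3\n)=o(\n^2)$. Hence $\Ex\,\Omega|Z|^4=o(\Ex\n^2)$, uniformly in $\delta$. Finally,
\[
 |Z|^{15/4}\lesssim\Omega|Z|^4+\beta^{15/8}\lesssim\Omega|Z|^4+R^{-1/2}\n^2+\delta^{15/8},
\]
and we let $\delta\to0$. $\Box$

\subsection{Spectrum of the Hessian}\label{sec:spec}

{\bf Proof of Lemma \ref{lem:spec}.}
Put $\nu=2\lam-1$ and $s=f^2$. For small $\nu$ the vortex is a smooth function of $\nu$, with exponentially decaying derivatives. This follows from the implicit function theorem in the radial class, where $L$ is invertible \cite{gs0}. We use repeatedly that a function with $\nabla v\in L^2$ admits cutoffs $\chi_n\to1$ with $\|v\nabla\chi_n\|\to0$.

{\it Step 1: the self-dual vortex.}
Let $\nu=0$. Then $rf'=(1-a)f$ and $a'=rw/2$. As $w$ decreases from $1$, we have $r^2w/4\le a<r^2/4$. Consequently
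\[
 (s-a)'=\frac{2(1-a)s}r-\frac{rw}2<\frac2r(s-a).
\]
So $(s-a)/r^2$ decreases to zero, and
\begin{equation}\label{eq:as}
 r^2w/4\le a<s .
\end{equation}

Identify $\alpha$ with $\alpha_1+i\alpha_2$, and put $\nabla_\pm=\nabla_1\pm i\nabla_2$ and $\p_\pm=\p_1\pm i\p_2$. We use the Bogomolny factorization \cite{we,st}, $L=\fD^*\fD$, where
\begin{gather*}
 \fD(\xi,\alpha)=(\nabla_+\xi-i\phi\alpha,\ \bar\phi\xi-i\p_-\alpha),\qquad
 \fD^*(h,q)=(-\nabla_-h+\phi q,\ i\bar\phi h-i\p_+q),\\
 \fD\fD^*=\operatorname{diag}(1+\nabla_+^*\nabla_+,\ H),\qquad H=-\Delta+s .
\end{gather*}
The kernel of $\fD$ is spanned by $T_1$ and $T_2$.

We claim that
\begin{equation}\label{eq:poin}
 \int w|q|^2<\|\nabla q\|^2\qquad\text{if }\ q\ne0,\ \nabla q\in L^2,\ \int wq=0 .
\end{equation}
Note that $\int_0^\infty wr\,dr=2$. A component of angular momentum $l\ne0$ satisfies $2\sup|q|^2\le\int(|q'|^2+l^2|q|^2/r^2)r\,dr$, which proves the claim for such components. For radial $q$, write the left side as a variance and use $|q(r)-q(r')|^2\le|\log(r/r')|\int|q'|^2r\,dr$. The ratio of the two sides of (\ref{eq:poin}) is then at most
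\[
 \int_0^\infty2a(1-a)\frac{dr}r=\int_0^1\frac as\,ds<1 ,
\]
by (\ref{eq:as}). This proves (\ref{eq:poin}).

It follows that $H=1-\Delta-w$ has exactly one eigenvalue $\omega_0^2$ below $1$. Let $y$ be its eigenfunction. A solution of $Hq=q$ with $\nabla q\in L^2$ has $\int wq=0$ and gives equality in (\ref{eq:poin}), so it vanishes. Let $Y$ be the normalization of $\fD^*(0,y)$, which is radial. Since $\fD^*(0,iy)=Gy$, we obtain
\begin{equation}\label{eq:gap}
 L\ge1\quad\text{on the orthogonal complement of }T_1,\ T_2,\ Y,\ Gy .
\end{equation}

Now suppose that $Lv=v$ and $\nabla v\in L^2$, and put $(h,q)=\fD v$. Then $q=0$ and $\nabla_+h=0$. So $h/\phi$ is meromorphic, has at most a simple pole at the origin, and is bounded at infinity. The threshold solutions are therefore
\begin{equation}\label{eq:res}
 v=(-\nabla_-h,\ i\bar\phi h),\qquad h=\Big(c_0+\frac{c_1}{x_1+ix_2}\Big)\phi,\qquad c_0,c_1\in\mathbb C .
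\end{equation}

{\it Step 2: parts (a) and (c).}
We use two results of \cite{l1}, proved there with interval arithmetic. Their coupling $1$ is our $\lam=1/2$.
\begin{itemize}
\item $\omega_0^2\in[0.777471875,\,0.77747375]$.
\item The Fermi golden rule coefficients form a definite form \cite[Proposition 4.3]{l1}. We need only the coefficient of the mode $Y$. Its non-vanishing says that $\lan N_2(Y),e\ran\ne0$ for some regular radial solution of $Le=4\omega_0^2e$.
\end{itemize}
The eigenvalue $\omega_0^2$ is simple and isolated in the radial class, so (a) follows by perturbation. Regular radial solutions of $Le=4\omega^2e$ depend continuously on $\nu$. They are $O(r^{-1/2})$, together with their gradients and uniformly in $\nu$, by the ordinary differential equation in Step 3. Since $N_2(Y)$ decays exponentially, (c) follows.

{\it Step 3: bounds on solutions.}
Let $Lv=\tau^2v$ and $\nabla v\in L^2$. Each channel of $v^\flat$ solves $(-\Delta+m_a^2-\tau^2)v_a=g_a$, where $g_a$ decays exponentially and is controlled by $\|\vr_0v\|$.

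If $\tau^2\le m_a^2$, pairing with $v_a$ gives $\|\nabla v_a\|\lesssim\|\vr_0v\|$. If $\tau^2-m_a^2=\kappa^2>0$, the Fourier transform $\hat g_a$ must vanish on the circle of radius $\kappa$. On each line through the origin it then has the two zeros $\pm\kappa$. Hence
\[
 |\hat v_a(k)|=\frac{|\hat g_a(k)|}{\big||k|^2-\kappa^2\big|}\le\|\hat g_a\|_{C^2},
\]
and $\|v_a\|_{H^1}\lesssim\|\vr_0v\|$, uniformly for bounded $\kappa>0$. In all cases $\|\nabla v\|\lesssim\|\vr_0v\|$ for bounded $\tau$.

If $\tau^2>2\lam$, this shows that $v\in H^1$. Expand $v$ in angular harmonics. Each coefficient, multiplied by $\sqrt r$, solves
\[
 c''+(\tau^2-\mathsf M)c=O(r^{-2})c .
\]
The positive quantity $|c'|^2+\lan(\tau^2-\mathsf M)c,c\ran$ has an integrable logarithmic derivative at infinity. So it tends to a nonzero limit unless $c=0$. Hence $v=0$, which is the second claim of (b).

{\it Step 4: compactness.}
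Suppose that the first claim of (b) fails for $\nu_n\downarrow0$, with solutions $v_n$ and $\tau_n^2\le2\lam_n$. Normalize by $\|\vr_0v_n\|=1$. By Step 3, a subsequence converges to a nonzero solution $v$ at $\nu=0$, with $\nabla v\in L^2$, $G^*v=0$ and $v\perp T_1,T_2,Y$. By (\ref{eq:gap}) we must have $\tau_n^2\to1$. So $v$ has the form (\ref{eq:res}).

If $\tau_n^2>1$ infinitely often, Step 3 bounds $(v_n)_A$ in $L^2$. This is impossible, since $i\bar\phi h\notin L^2$. So we may assume that $\tau_n^2\le1$.

Let $\mathsf q_\nu$ be the quadratic form of $L-1$, extended to functions with $\nabla v\in L^2$. Then $\mathsf q_{\nu_n}(v_n)\le0$. The products of $v_n$ with the four vectors in (\ref{eq:gap}) are $O(\nu_n)$, so $\mathsf q_0(v_n)\ge-C\nu_n^2$. By (\ref{eq:L}), the quotient $(\mathsf q_\nu-\mathsf q_0)/\nu$ is the sum of $\int(\Re\bar\phi\xi)^2$ and of terms with exponentially decaying coefficients. Fatou's lemma now gives
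\begin{equation}\label{eq:neg}
 \mathsf q'(v):=\p_\nu\mathsf q_\nu(v)\big|_{\nu=0}\le0 .
\end{equation}

{\it Step 5: the sign of $\mathsf q'$.}
We contradict (\ref{eq:neg}). For general $\nu$, the Bogomolny identity gives
\[
 \lan v,Lv\ran=\|\fD v\|^2+\int\big\{(B-\lam w)|\xi|^2+\nu(\Re\bar\phi\xi)^2+2\Im\big(\overline{\nabla_+\phi}\,\alpha\xi\big)\big\}.
\]
The vortex equations imply $H(w/2-B)=|\nabla_+\phi|^2-\nu sw/2$. Hence, at $\nu=0$,
\[
 \p_\nu(2B-w)=g,\qquad\text{where}\quad g:=H^{-1}(sw)>0 .
\]
For $v$ as in (\ref{eq:res}) we have $\fD v=(h,0)$. An integration by parts gives
\[
 \p_\nu\|\fD v\|^2=\int\p_\nu(2B+s)\,|h|^2=\int g|h|^2 .
\]
The terms containing $\alpha\xi$ and $(\bar\phi\xi)^2$ have nonzero angular momentum and integrate to zero. Therefore
\[
 \mathsf q'(v)=\int g|h|^2+\frac12\int(g+2s-1)|\nabla_-h|^2 .
\]
The coefficients $c_0$ and $c_1$ do not couple, so there are two cases.

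If $h=\phi$, then $|\nabla_-h|^2=|\nabla s|^2/s=Hw$. So $\int g|\nabla_-h|^2=\int sw^2$. Since $\Delta\log s=-w$ away from the origin, $\int(2s-1)|\nabla s|^2/s=-\int sw^2$. Thus $\mathsf q'(v)=\int gs>0$.

If $h=\phi/(x_1+ix_2)$, put $e^\Psi=s/r^2$. Then $|\nabla_-h|^2=e^\Psi|\nabla\Psi|^2$, $\Delta\Psi=-w$ and $\Psi'=-2a/r$. Integrate by parts, take $s$ as the variable, and use (\ref{eq:as}):
\begin{align*}
 \frac1{2\pi}\int(2s-1)|\nabla_-h|^2&=\int_0^1\Big\{\frac{(2s-1)(1-s)}{2(1-a)}+\frac{4sa}{r^2}\Big\}ds\\
 &\ge-\int_0^{1/2}\frac{1-2s}2\,ds+\int_0^1s(1-s)\,ds=\frac1{24}.
\end{align*}
Since $g>0$, we again have $\mathsf q'(v)>0$. This contradicts (\ref{eq:neg}) and proves (b). $\Box$

\section{Appendices}\label{sec:app}

\subsection{Appendix 1: The Cauchy problem and boosts}\label{sec:cauchy}

For smooth data see \cite{bm}. We recall the argument at energy regularity.

In the Lorenz gauge, the perturbation of $(Q_z,A_0=0)$ solves a semilinear wave system with bounded coefficients. Its nonlinear terms are of the types $v^2$, $v\p v$ and $v^3$. The two-dimensional Strichartz estimate bounds $v$ in $L^4_tL^\infty_x$, locally in time, for data in $H^1\times L^2$. So the nonlinear terms lie in $L^4_tL^2_x$.

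A contraction argument now gives a unique solution in $C(H^1\times L^2)$, with finite speed of propagation. The time of existence depends only on the norm of the data. The Gauss law propagates the Lorenz condition. Changing the gauge after each step and using (\ref{eq:barrier}), we continue the solution for all time. Undoing these changes by solutions of $\Box\chi=0$ gives a single Lorenz gauge on $\R^{1+2}$.

In this gauge $\Box(\psi,A_\mu)\in L^2_{loc}$. Hence mollification justifies the conservation of the stress tensor $T^{\mu\nu}$. It also shows that the solution has $H^1_{loc}\times L^2_{loc}$ traces on spacelike planes, which depend continuously on the plane.

In each nonlinear term, all factors but one converge strongly locally when the solutions converge weakly. By uniqueness, locally weakly convergent data therefore give locally weakly convergent solutions. Together with the uniqueness of the representation (\ref{eq:orth}), this shows that $S_t$ is continuous on $\cK$.

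\medskip\noindent{\bf Proof of Lemma \ref{lem:boost}.}
Apply the divergence theorem to $T^{\mu\nu}$ between the planes $t=0$ and $t=\vv\cdot x$. The lateral flux at radius $\rho$ tends to zero, because it is bounded by the initial energy outside radius $\rho/2$. So $(\cH,P)$ transforms as a vector. In particular, for $0\le c\le1$ the boost by $c\vv$ has energy at most $\cH$.

Suppose first that the data are a gauge transform of the vacuum outside a disc. Then the solution is of this form outside a cone. The boosted data thus depend continuously on $c$ in $H^1\times L^2$, modulo gauge. By (\ref{eq:barrier}) they cannot leave $\cK_k(C\e)$.

In either frame, and on every unit cube, the electromagnetic field is that of vortices on the world lines, up to $O(\e)$ in $L^2$. So the two families of world lines stay within a bounded distance of each other.

General data are strong limits of data of this special kind. To see this, cut off $U$ to the vacuum outside a large disc. Then project the restriction of $\Pi$ to a larger disc onto the orthogonal complement of the range of $G_U$ on $H^1$ of that disc, and extend it by zero. This restores the Gauss law. The boosted data of the approximations converge locally and satisfy uniform bounds, so the conclusion passes to the limit. $\Box$

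\subsection{Appendix 2: Proof of Lemma \ref{lem:scat}}\label{sec:scat}

We have $4\omega^2>2\lam$, and this is not an eigenvalue of $L$, by Lemma \ref{lem:spec}(b). Outside a disc, $L$ is an exponentially decaying perturbation of $-\Delta+\mathsf M$. By the limiting absorption principle \cite{ag}, the outgoing resolvent ${\cal G}=(L-4\omega^2-i0)^{-1}$ exists. Comparison with the free kernel shows that, on the unit disc about $x$,
\[
 \|{\cal G}g\|_{H^{j+1}}\lesssim\lan x\ran^{-1/2}\|e^{\lan\cdot\ran/4}g\|_{H^{j-1}(\R^2)},\qquad j=0,1.
\]

Let $d(x)=\min_l|x-z_l|$, and let ${\cal Y}$ be the space with norm $\|e^{d/4}g\|$. Let $(\theta_l)$ be the partition of unity obtained by normalizing the functions
\[
 e^{-\lan x-z_l\ran}\prod_{i\ne l}\chi_{out}(x-z_i).
\]
The map $\iota_l$ can be inverted on the support of $\theta_l$. Define
\[
 {\cal P}g=\sum_l\iota_l\,{\cal G}\,\iota_l^{-1}(\theta_lg).
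\]
By (\ref{eq:comm}), $(L_z-4\omega^2){\cal P}=1+{\cal R}$, where ${\cal R}$ has norm $O(R^{-1/2})$ on ${\cal Y}$. For the same reason, $g_j:=(L_z-4\omega^2)\iota_je$ is $O(R^{-1/2})$ in ${\cal Y}$. We take $e_j$ to be the real part, in the complexification, of
\[
 \iota_je-{\cal P}(1+{\cal R})^{-1}g_j .
\]
The bounds on $e_j$ and $e_j-\iota_je$ follow.

A covariant derivative in $z$ either falls on a smooth coefficient or replaces ${\cal G}$ by $[\nabla,{\cal G}]$. That commutator maps weighted $L^2$ to local $H^1$ with the same decay. This gives the bound on $\cD e_j$. $\Box$

\subsection{Appendix 3: Proof of Lemma \ref{lem:strong}}\label{sec:strong}

By compactness it suffices to consider states which converge in $\cK$ to a free vortex, of velocity $\vv$ say. We must bound $\limsup\int_0^{T_0}d_\rho^2\,dt$ independently of $T_0$.

In the Lorenz gauge, $\psi$ and $A_\mu$ converge strongly in $L^q_{loc}$ for every $q<\infty$. The covariant derivatives $D_\mu\psi$ and the dual field strength $F^*_\mu$ converge weakly. Let $\delta D_\mu\psi$ and $\delta F^*_\mu$ be their differences from the limit.

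The Lagrangian densities of these differences tend to zero as distributions. For $\psi$, this follows from the equation for $\Box|\psi|^2$. For the field strength, it follows from
\[
 F^{\mu\nu}F_{\mu\nu}=2\p_\mu(A_\nu F^{\mu\nu})-2A_\nu\p_\mu F^{\mu\nu}
\]
and Maxwell's equations. So, along a subsequence, the defect of the stress tensor is the measure
\[
 \Theta^{\mu\nu}=\lim\Big\{\Re\big(\delta D^\mu\psi\,\overline{\delta D^\nu\psi}\big)+\delta F^{*\mu}\,\delta F^{*\nu}\Big\}.
\]
It is conserved and positive semidefinite, and $\sum_i\Theta^{ii}=\Theta^{00}$. Its mass on time slices is bounded by the energy.

Put $y=x-\vv t$. The bounded quantity $\int\p_i\lan y\ran\,(\Theta^{0i}-\vv^i\Theta^{00})$ has time derivative
\[
 \int\p_i\p_j\lan y\ran\,\big(\Theta^{ij}-\vv^i\Theta^{0j}-\vv^j\Theta^{0i}+\vv^i\vv^j\Theta^{00}\big)\ \ge\ (1-|\vv|)^2\int\lan y\ran^{-3}\Theta^{00}.
\]
Hence $\int_0^{T_0}\int_{|y|<\rho+1}\Theta^{00}\le C_\rho$. The centres $z_1(t)$ converge to $\vv t$. So this integral controls $\limsup\int_0^{T_0}d_\rho^2\,dt$. $\Box$

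\begin{thebibliography}{99}\small
\bibitem{ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory. Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem{ammw} A. Alonso-Izquierdo, N. Manton, J. Mateos Guilarte, A. Wereszczy\'nski, Collective coordinate models for 2-vortex shape mode dynamics. Phys. Rev. D 110 (2024).
\bibitem{bm} J. Burzlaff, V. Moncrief, The global existence of time-dependent vortex solutions. J. Math. Phys. 26 (1985).
\bibitem{cly} G. Chen, Y. Li, Z. Yang, Asymptotic stability of moving kinks with an internal mode. arXiv:2611.13279.
\bibitem{g} S. Gustafson, Dynamic stability of magnetic vortices. Nonlinearity 15 (2002).
\bibitem{gs0} S. Gustafson, I.M. Sigal, The stability of magnetic vortices. Comm. Math. Phys. 212 (2000).
\bibitem{gs} S. Gustafson, I.M. Sigal, Effective dynamics of magnetic vortices. Adv. Math. 199 (2006).
\bibitem{jt} A. Jaffe, C. Taubes, {\it Vortices and Monopoles}. Birkh\"auser, 1980.
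\bibitem{kk} A.I. Komech, A.A. Komech, On global attraction to solitary waves for the Klein-Gordon equation coupled to nonlinear oscillator. arXiv:math/0608605.
\bibitem{km} M. Kowalczyk, Y. Martel, Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode. arXiv:2203.04143.
\bibitem{kmm} M. Kowalczyk, Y. Martel, C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space. J. Amer. Math. Soc. 30 (2017).
\bibitem{l1} J. L\"uhrmann, J.M. Palacios, F. Pusateri, W. Schlag, S. Shahshahani, Asymptotic stability of the degree-one vortex in the abelian Yang-Mills-Higgs model: Spectral theory and numerics. arXiv:2608.10608.
\bibitem{l2} The same authors, Asymptotic stability of the degree-one vortex in the abelian Yang-Mills-Higgs model: Linear theory. arXiv:2608.10609.
\bibitem{l3} The same authors, Asymptotic stability of the degree-one vortex in the abelian Yang-Mills-Higgs model. arXiv:2608.10610.
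\bibitem{mm} Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations. Arch. Ration. Mech. Anal. 157 (2001).
\bibitem{sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations. Comm. Pure Appl. Math. 38 (1985).
\bibitem{si} I.M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions. Comm. Math. Phys. 153 (1993).
\bibitem{sw} A. Soffer, M.I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations. Invent. Math. 136 (1999).
\bibitem{st} D. Stuart, Dynamics of Abelian Higgs vortices in the near Bogomolny regime. Comm. Math. Phys. 159 (1994).
\bibitem{we} E. Weinberg, Multivortex solutions of the Ginzburg-Landau equations. Phys. Rev. D 19 (1979).
\end{thebibliography}

\end{document}
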